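\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Partial Cauchy data and complex principal parts]
{Partial Cauchy data for two-dimensional elliptic operators with complex principal part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a smooth second-order elliptic operator in the plane from Cauchy data on an arbitrary open part of the boundary, when all coefficients, including the leading ones, are complex. A generic operator is determined, among all operators of this class, up to a diffeomorphism, a gauge transformation and a scalar factor. Genericity cannot be omitted, because complex changes of variables give counterexamples at a dense set of operators. We prove the corresponding results for complex anisotropic conductivities, and we find all such conductivities in a simply connected domain that have the boundary data of the homogeneous medium.
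\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\Omega\subset\R^2$ is a smoothly bounded domain, possibly multiply connected, with compact closure and outer normal $\nu$. Measurements are made on a nonempty open set $\wt\Gamma\subset\partial\Omega$. Let $\mathcal E$ be the set of operators
\begin{equation}\label{op}
L=\Delta_g+Y+q,\qquad
\Delta_g=\frac1{\sqrt{\det g}}\sum_{j,k=1}^2\partial_k\bigl(\sqrt{\det g}\,g^{jk}\partial_j\bigr),
\end{equation}
with coefficients in $C^\infty(\overline\Omega)$. Here $Y$ is a complex vector field, $q$ is a complex function, and $g$ is a \emph{complex} symmetric matrix with positive definite real part. The square root is the principal one. Every smooth properly elliptic second-order operator takes this form after multiplication by a nonvanishing function. With the $C^\infty$ topology, $\mathcal E$ is a Baire space.

Put $\partial_{\nu_g}=\sqrt{\det g}\sum g^{jk}\nu_k\partial_j$ and
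\[
\mathcal C_L=\bigl\{(u|_{\wt\Gamma},\partial_{\nu_g}u|_{\wt\Gamma})\ :\
u\in H^1(\Omega),\ Lu=0,\ \operatorname{supp}(u|_{\partial\Omega})\subset\wt\Gamma\bigr\}.
\]
These data are unchanged by (i) gauge transformations, (ii) scalar factors, and (iii) changes of variables. Accordingly, we call $L_1$ and $L_2$ \emph{equivalent} if there are a smooth diffeomorphism $F$ of $\overline\Omega$ and nonvanishing $h,\beta\in C^\infty(\overline\Omega)$ such that
\begin{equation}\label{equiv}
\begin{gathered}
L_2(h\,u\circ F)=\beta h\,(L_1u)\circ F\quad\text{for all }u,\\
F=\mathrm{Id},\quad h=1,\quad\partial_\nu h=0\quad\text{on }\wt\Gamma.
\end{gathered}
\end{equation}

Imanuvilov, Uhlmann and Yamamoto \cite[Theorem 1.1]{IUY2} proved that these are the only obstructions when both metrics are real and their conformal classes agree to first order on $\wt\Gamma$. Our main result allows complex metrics and has no hypothesis on $\wt\Gamma$.

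\begin{theorem}\label{main}
There is a residual set $\mathcal E_*\subset\mathcal E$ with the following property. For $L_1\in\mathcal E_*$ and every $L_2\in\mathcal E$, we have $\mathcal C_{L_1}=\mathcal C_{L_2}$ if and only if $L_1$ and $L_2$ are equivalent.
\end{theorem}

The operator $L_2$ need not be generic or close to $L_1$, and neither metric needs to be close to a real one.

Complex principal parts arise in impedance tomography with alternating current. By a \emph{complex conductivity} we mean a symmetric matrix $\sigma\in C^\infty(\overline\Omega)$ with positive definite real part. Let $\Lambda_\sigma f=\nu\cdot\sigma\nabla u|_{\wt\Gamma}$, where $\dv(\sigma\nabla u)=0$ and $u|_{\partial\Omega}=f\in C_0^\infty(\wt\Gamma)$. Write
\[
F^*\sigma=(\det DF)\,(DF)^{-1}(\sigma\circ F)(DF)^{-T}.
\]

\begin{theorem}\label{cond}
For $\sigma_1$ in a residual set of complex conductivities and every complex conductivity $\sigma_2$, we have $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$ if and only if $\sigma_2=F^*\sigma_1$ for a diffeomorphism $F$ of $\overline\Omega$ with $F|_{\wt\Gamma}=\mathrm{Id}$.
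\end{theorem}

Both statements are false without an exceptional set, and that set is dense.

\begin{theorem}\label{non}
Let $L\in\mathcal E$ have coefficients that are real analytic in some disc, and let zero not be a Dirichlet eigenvalue of $L$. Then $L$ is a limit of operators in $\mathcal E$ that have the same Cauchy data as $L$ on all of $\partial\Omega$ but are not equivalent to $L$. If $L$ is a conductivity operator, they can be chosen to be conductivity operators.
\end{theorem}

These examples come from complex coordinate stretching, which is familiar from perfectly matched layers \cite{ChW}. The main step of this paper is a local converse: an operator with the same data as an analytic one is obtained from it by a complex change of variables and a gauge transformation. For the homogeneous medium this gives a complete answer.

\begin{theorem}\label{invis}
Let $\Omega$ be simply connected and $\wt\Gamma=\partial\Omega$. A complex conductivity satisfies $\Lambda_\sigma=\Lambda_I$ if and only if $\sigma=F^*I$ for a smooth map $F:\overline\Omega\to\C^2$ with $\det DF\neq0$ and $F|_{\partial\Omega}=\mathrm{Id}$.
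\end{theorem}

\noindent{\bf Remark.} The set $\mathcal E_*$ comes from a category argument and is not explicit. We do not know whether every nowhere analytic operator is determined by its data. If both metrics are known to be real, \cite{IUY2} needs no exceptional set. Theorem \ref{non} shows that one is needed as soon as $L_2$ may have a complex metric, even if $L_1=\Delta$.

For the Schr\"odinger equation in two dimensions, uniqueness is due to Bukhgeim \cite{Bu} with full data, and to \cite{IUY1} and, on surfaces, \cite{GT} with partial data. Real anisotropic conductivities of class $L^\infty$ are treated in \cite{ALP}, and complex isotropic conductivities with small imaginary part in \cite{Fr}. Recent work covers $L^p$ potentials, $p>1$, with full data \cite{CW,Fe}, and real scalar $L^\infty$ conductivities with partial data \cite{Ha}. In dimensions at least three, local data determine a smooth Riemannian metric \cite{OA}, also in the presence of complex lower-order terms \cite{CFKU}. In all these results the principal part is a scalar multiple of a real one. We know of no earlier uniqueness theorem for a general smooth complex principal part.

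A complex metric in the plane defines two different complex structures. Isothermal coordinates therefore do not reduce \eqref{op} to the Laplacian, and the harmonic Carleman weights of \cite{IUY2} are not available. We instead continue the identification of the two operators across a curve. The continuation of a mixed Green kernel, the shrinking radii \eqref{ps} and the continuity argument accompanying them are ideas of \cite{OA}, in the form described in \cite{CFKU}. Our additions are to separate the two complex structures by means of Vekua's representation \cite{Ve} for one of the operators, a Carleman estimate for the resulting system of moments, and rapidly oscillating perturbations that force complex changes of variables to be almost real.

Section 2 contains the Carleman estimate, and Section 3 applies it to families of analytic functionals. Section 4 proves the local converse mentioned above. The theorems are proved in Sections 5 and 6.

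\section{Carleman estimate}

\noindent{\bf Notations.} A properly elliptic operator has two characteristic vector fields $X_\pm$. They are proportional to $\partial_2+\tau_\pm\partial_1$, where $\im\tau_+<0<\im\tau_-$. Solving two Beltrami equations gives local complex coordinates $z$ and $w$ with $X_+z=0$ and $X_-w=0$. The first preserves orientation and the second reverses it. We normalize $X_+=\partial/\partial\overline z$ in the coordinate $z$ and $X_-=\partial/\partial\overline w$ in the coordinate $w$. Then $\Box_\pm=\overline{X_\pm}X_\pm$ are real elliptic operators.

The Hodge operator of $g$ satisfies $*dz=-i\,dz$ and $*dw=i\,dw$. We multiply $L$ by the volume form of $g$. Thus $L$ and its formal transpose $L^t$ map functions to $2$-forms, their principal part is $d*d$, and the factor $\beta$ in \eqref{equiv} disappears. The Cauchy data of $u$ on a curve are the restrictions of $u$ and $*du$.

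Locally $L$ is a multiple of $(X_++a_+)(X_-+a_-)+a_0$. Put
\begin{equation}\label{system}
\begin{gathered}
U[u]=(U_+,U_-)=((X_-+a_-)u,\ u),\\
\mathcal DU=\bigl((X_++a_+)U_++a_0U_-,\ (X_-+a_-)U_--U_+\bigr).
\end{gathered}
\end{equation}
Then $Lu=0$ is equivalent to $\mathcal DU[u]=0$.

When working on one side of a smooth curve $\gamma$, we use coordinates in which $X_+=\frac12(\partial_1+i\partial_2)$, that side is a small closed upper half-disc $\U$, and $\gamma$ is its diameter. For a fixed $K_0\ge1$ put
\[
t=x_2+K_0(x_1^2-x_2^2),\qquad \U_\delta=\{x\in\U:t\le\delta\}.
\]
Then $\Box_+t=0$ and, after shrinking $\U$, we have $t\asymp x_2+x_1^2$ on $\U$.

For a complex function $c$ and a positive function $r$, both of class $C^2$, define
\begin{equation}\label{Q}
\Q_\pm(c,r)=r^{-2}\Bigl\{\bigl(|X_\pm r|-|X_\pm c|\bigr)^2-r\bigl(\Box_\pm r+|\Box_\pm c|\bigr)\Bigr\}.
\end{equation}
Positivity of $\Q_\pm$ is a form of the pseudoconvexity condition for the disc bundle $\{|\zeta-c(x)|<r(x)\}$; compare \cite{BR}.

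\begin{proposition}\label{carl}
Fix one of the two signs and omit it. Let $N\in\R$, and let $v_n\in H_0^1$, $n\ge0$, be a rapidly decreasing sequence. Put
\[
(Pv)_n=Xv_n+(n+N)\frac{Xr}{r}v_n+n\frac{Xc}{r}v_{n-1}.
\]
Then, with Lebesgue measure in the corresponding complex coordinate,
\begin{equation}\label{carleman}
\sum_n\int\bigl((2n+1)\Q-(2N-1)\Box\log r\bigr)|v_n|^2\le\sum_n\int|(Pv)_n|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Write $P=X+a(\mathsf N+N)+b\mathsf S$, where $a=Xr/r$, $b=Xc/r$, $(\mathsf Nv)_n=nv_n$ and $(\mathsf Sv)_n=nv_{n-1}$. Since $[\mathsf N,\mathsf S]=\mathsf S$ and $[\mathsf S^*,\mathsf S]=2\mathsf N+1$,
\[
[P^*,P]=-2(\Box\log r)(\mathsf N+N)+|b|^2(2\mathsf N+1)+e\mathsf S+\overline e\,\mathsf S^*,
\]
with $e=\overline ab-\overline Xb=2\overline ab-\Box c/r$. Pointwise we have
\[
2|\langle\mathsf Sv,v\rangle|\le\sum(2n+1)|v_n|^2,\qquad -\Box\log r+|b|^2-|e|\ge\Q .
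\]
Now use $\|Pv\|^2\ge([P^*,P]v,v)$.
\end{proof}

The scalar version of this computation is the classical estimate
\begin{equation}\label{scalar}
2\int(\Box\psi)|v|^2e^{2\psi}\le\int|Xv|^2e^{2\psi}.
\end{equation}
Apply it to both components of \eqref{system}, with large multiples of a weight that is strictly subharmonic for both $\Box_\pm$. Any function without critical points becomes such a weight after convexification. In the usual way we obtain uniqueness in the Cauchy problem for $L$ and $L^t$. We also obtain, for solutions in a connected open set $A$ and nonempty open sets $A_0,A_1\Subset A$,
\begin{equation}\label{three}
\|u\|_{L^2(A_1)}\le C\|u\|_{L^2(A_0)}^\theta\|u\|_{L^2(A)}^{1-\theta}
\quad\text{for some }\theta\in(0,1).
\end{equation}

\begin{proposition}\label{near}
For every $\theta>0$ there are $\delta,C>0$ with the following property. If $Lu=0$ in $\U$, the Cauchy data of $u$ have norm at most $1$ in $C^2(\gamma)$, and $\|u\|_{H^1(\U)}\le M$ with $M\ge1$, then $\|u\|_{L^2(\U_\delta)}\le CM^\theta$.
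\end{proposition}

\begin{proof}
For large $K$, the function $\phi=t-Kt^2$ is increasing in $t$ and satisfies $\Box_\pm\phi<0$ on some $\U_{2\delta_0}$. Subtract from $U[u]$ an extension of $U[u]|_\gamma$ that is bounded in $C^1$. Cut off in $\delta_0<t<2\delta_0$ and use \eqref{scalar} with $\psi=-\tau\phi$. For large $\tau$,
\[
\|u\|_{L^2(\U_\delta)}\le Ce^{\tau\phi(\delta)}\bigl(1+Me^{-\tau\phi(\delta_0)}\bigr).
\]
Take $\tau=\tau_0+\log M/\phi(\delta_0)$ and $\phi(\delta)\le\theta\phi(\delta_0)$.
\end{proof}

\section{Estimates for analytic functionals}

For $x\in\U$ let $\mu_x$ be a linear map from polynomials in $\zeta\in\C$ to $\C^2$. We say that $\mu$ is \emph{carried} by compact sets $S(x)\subset\C$ if, for every $\eta>0$,
\[
|\mu_x(f)|\le C_\eta\sup\{|f(\zeta)|:\operatorname{dist}(\zeta,S(x))\le\eta\}
\]
uniformly in $x$ and $f$. It is \emph{strictly carried} by the discs $(c,r)$, with centers $c(x)$ and radii $r(x)$, if it is carried by the discs $(c,\theta r)$ for some $\theta<1$.

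In this section $Z$, $m$ and $x\mapsto\mu_x(f)$ are of class $C^{20}(\U)$, and $Z=x_1+ix_2+O(|x|^2)$. We assume
\begin{gather}
\mu(1)=0,\qquad \mu(\zeta)=(0,m),\qquad \mathcal D[\mu(f)]=f'(Z)\,\mathcal D(0,m),\label{A1}\\
\mu=0\ \text{ and }\ \nabla m=0\ \text{ on }\gamma,\qquad X_+Z=e\,m\ \text{ with }e\in C^1(\U),\label{A2}\\
\mu\text{ is carried by a fixed half-disc }S_0=\{|\zeta|\le R_0,\ \im\zeta\ge0\}.\label{A3}
\end{gather}

\begin{proposition}\label{vanish}
Under these assumptions, $\mu_x=0$ for all $x\in\U$ near $0$.
\end{proposition}

The proof consists in shrinking the carriers. Given discs $(c,r)$, consider the moments
\[
v_n(x)=\mu_x\Bigl(\Bigl(\frac{\zeta-c(x)}{r(x)}\Bigr)^n\Bigr).
\]
They vanish on $\gamma$. By Cauchy's inequalities, the discs carry $\mu$ if and only if $|v_n|\le C_\eta e^{\eta n}$ for every $\eta>0$. They carry it strictly if and only if $v_n$ decays exponentially. By \eqref{A1}, with $N=0$ in the definition of $P_\pm$,
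\begin{equation}\label{mom}
\bigl((P_+v^+)_n,(P_-v^-)_n\bigr)=\mathsf A v_n+\frac nr\Bigl(\frac{Z-c}{r}\Bigr)^{n-1}\mathcal D(0,m),
\end{equation}
where the bounded matrix $\mathsf A(x)$ depends only on $\mathcal D$.

\begin{proposition}\label{discs}
Let $(c_s,r_s)$, $s_0\le s\le s_1$, be a continuous family in $C^2(\U_\delta)$ such that $|Z-c_s|<r_s$ and $\Q_\pm(c_s,r_s)>0$ on $\U_\delta$. Suppose that each $(c_s,r_s)$ strictly carries $\mu$ near $\{t=\delta\}$, and that $(c_{s_1},r_{s_1})$ carries $\mu$ on $\U_\delta$. Then each $(c_s,r_s)$ strictly carries $\mu$ on $\U_\delta$.
\end{proposition}

\begin{proof}
Carrying is a closed condition on $s$, and strict carrying is an open one. It is enough to show that the first implies the second for a fixed $s$.

Let $\chi(t)$ vanish at $t=\delta$ and equal $1$ outside the neighborhood where $v_n$ is known to decay exponentially. For $J\ge1$ and small $\varepsilon>0$ put
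\[
\widehat v_n=\chi r^{-1/2}e^{\varepsilon\phi_J(n)}v_n,\qquad\phi_J(n)=n\,\frac{J-n}{J+n}.
\]
This sequence decays exponentially. By \eqref{mom} it does so also in $H^1_0$. We have $|\phi_J'|\le1$ and $|\phi_J''|\le4/(n+1)$. Hence conjugation by $e^{\varepsilon\phi_J}$ replaces the factor $n$ in $\mathsf S$ by numbers $d_n$ with
\[
d_n=n(1+O(\varepsilon)),\qquad d_{n+1}^2-d_n^2=(2n+1)(1+O(\varepsilon)),
\]
uniformly in $J$. The proof of \eqref{carleman}, with $N=1/2$, therefore applies with $\Q_\pm-C\varepsilon$ in place of $\Q_\pm$.

The last term of \eqref{mom} and the terms containing $\nabla\chi$ decay exponentially. For small $\varepsilon$ we get
\[
\sum(2n+1)\|\widehat v_n\|^2\le C\sum\|\widehat v_n\|^2+C
\]
with $C$ independent of $J$. The terms with large $n$ on the right are absorbed, and the remaining ones are bounded. Letting $J\to\infty$ gives $\|v_n\|_{L^2}\le Ce^{-\varepsilon n}$. Elliptic estimates for $X_\pm(\chi v_n^\pm)$ and \eqref{mom} improve $L^2$ to $L^4$, and then to $L^\infty$, with a loss polynomial in $n$.
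\end{proof}

\begin{proposition}\label{centered}
There is $C_0$ with the following property for small $\delta$. Suppose that on $\U_\delta$
\begin{equation}\label{cc}
\Box_+\log r\le0,\qquad \Q_+(Z,r)\ge C_0,\qquad r+|\nabla r|^2+r|\nabla^2r|\le C_0^{-1}.
\end{equation}
Then $\Q_-(Z,r)>0$. If also $(Z,r)$ strictly carries $\mu$ on $\U_\delta$, then for $1/2\le N\le10$
\begin{multline}\label{ce}
\|r^{-N-2}m\|^2_{L^2(\U_{\delta/2})}+\sum_n\|r^{-N}v_n\|^2_{L^2(\U_{\delta/2})}\\
\le C\|r^{-N-1}(|m|+|\nabla m|)\|^2_{L^2(\U_\delta)}
+C\delta^{-2}\sum_n\|r^{-N}v_n\|^2_{L^2(\U_\delta\setminus\U_{\delta/2})}.
\end{multline}
\end{proposition}

\begin{proof}
Since $X_-Z(0)\ne0$, the last condition in \eqref{cc} gives $\Q_-\ge r^{-2}/C$ and $|\Box_-\log r|\le CC_0^{-1}r^{-2}$. Apply \eqref{carleman} to both components of $\chi r^{-N}v_n$, where $\chi=1$ on $\U_{\delta/2}$ and $\chi=0$ at $t=\delta$. For large $C_0$ the term $\mathsf Av_n$ is absorbed. The source in \eqref{mom} occurs only for $n=1$, and $v_1^-=m/r$.
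\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
\emph{Step 1. For some $\varepsilon>0$ and $C_1$, the discs $(Z,C_1t^{1+\varepsilon})$ carry $\mu$ near $0$.}

At the origin $X_-Z/X_-t=i+\tau_-$. Choose $\eta\in(0,1/4)$, and $K_0$ in the definition of $t$, so that near $0$ in $\U$
\[
\im(X_-Z/X_-t)\ge1+8\eta,\qquad \im Z\le(1+\eta)t .
\]
For $0<s\le\delta$ and $0<\varepsilon<\min(\eta,1/5)$ set
\[
\tau=t+s,\quad \varrho=\tau^{1+\varepsilon}-K\tau^2,\quad c_s=Z+ia\varrho,\quad r_s=a'\varrho,\quad a'=a+1+4\eta .
\]
The constants $K,\delta,a,\varepsilon$ are chosen in this order. For large $K$ and then small $\delta$, we have $\tau^\varepsilon/2\le\varrho'\le1+\varepsilon$ on $\U_\delta$, and $\Box_\pm\varrho=I_\pm+J_\pm$ with
\begin{gather*}
I_\pm=\varepsilon(1+\varepsilon)\tau^{\varepsilon-1}|X_\pm t|^2,\\
J_\pm=-2K|X_\pm t|^2+\varrho'\Box_\pm t\le-|\Box_\pm Z|.
\end{gather*}
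It follows that
\[
\Box_\pm r_s+|\Box_\pm c_s|\le2a'I_\pm+(a'-a)J_\pm+|\Box_\pm Z|\le2a'I_\pm .
\]
Since $X_+Z=O(t)$, we also have, for small $\delta$ and with $c_0>0$ independent of $a$ and $\varepsilon$,
\begin{align*}
|X_+r_s|-|X_+c_s|&\ge\varrho'|X_+t|-|X_+Z|\ge c_0\tau^\varepsilon,\\
|X_-c_s|-|X_-r_s|&\ge\bigl(1+8\eta-(1+4\eta)\varrho'\bigr)|X_-t|\ge c_0 .
\end{align*}
Consequently
\begin{equation}\label{step1}
r_s^2\,\Q_\pm(c_s,r_s)\ge(c_0^2-C\varepsilon a'^2)\tau^{2\varepsilon}.
\end{equation}

We require $K\delta\le\eta/2$ and $\delta^\varepsilon\ge1-\eta/2$. Wherever $\tau\ge\delta$ we then have $(1-\eta)\delta\le\varrho\le2\delta$, and the lowest point of the disc has imaginary part at most $-\eta\delta$. Fix $a$ so large that all such discs contain a fixed neighborhood of $S_0$. Then fix $\varepsilon$ so small that the right side of \eqref{step1} is positive. The inequality $\tau\ge\delta$ holds on $\U_\delta$ if $s=\delta$, and near $\{t=\delta\}$ for every $s>0$. By \eqref{A3} and Proposition \ref{discs}, $(c_s,r_s)$ carries $\mu$ for every $s>0$. This proves the claim with $C_1=2a'$.

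\emph{Step 2. We have $|m|+|\nabla m|\le Ct^7$.}

Let $\kappa=1+\varepsilon/2$ and $r=(t+s)^\kappa$, $0<s\le\delta$, with a new small $\delta$. By \eqref{Q} and \eqref{A2}, for any radius $r$,
\begin{equation}\label{Qplus}
\Q_+(Z,r)\ge-\Box_+\log r-Cr^{-1}\bigl(|m|\,|\nabla\log r|+|m|+|\nabla m|\bigr).
\end{equation}
For the present $r$, the first term is comparable to $(t+s)^{-2}$ and the second is $O((t+s)^{-\kappa})$. Thus \eqref{cc} holds. By Step 1, $(Z,r/4)$ carries $\mu$, so the last sum in \eqref{ce} is bounded independently of $s$. Letting $s\to0$, we obtain
\begin{equation}\label{gain}
t^{-\kappa(N+1)}(|m|+|\nabla m|)\in L^2\quad\Longrightarrow\quad t^{-\kappa(N+2)}m\in L^2 .
\end{equation}

Give $x_1$ the weight $1/2$ and $x_2$ the weight $1$. Suppose that the lowest nonzero part of the Taylor expansion of $m$ has weight $k<8$. By \eqref{A2}, $k\ge2$. The area of $\U_\delta$ is comparable to $\delta^{3/2}$, so $t^{-p}m\in L^2$ exactly when $p<k+3/4$. Moreover $\nabla m=O(t^{k-1})$. Choose $N$ with $\kappa(N+2)=k+3/4$. Then $1/2\le N\le10$ and $\kappa(N+1)<(k-1)+3/4$, which contradicts \eqref{gain}. Hence all terms of weight less than $8$ vanish, and the claim follows.

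\emph{Step 3. Conclusion.}

For $0<s\le\delta$ and $0<t_0\le\delta/8$ define
\begin{equation}\label{ps}
p_s=s\log\bigl(1+e^{(t-t_0)/s}\bigr),\qquad r_s=\delta^{\kappa-4}e^{-2C_0|x|^2}p_s^4 .
\end{equation}
As a function of $t$, $p_s$ is log-concave and $0<p_s'<1$. On $\U_\delta$ we have $t-t_0\le p_s\le2\delta$. For small $\delta$ it follows that $r_s\ge p_s^4$, that $\Box_+\log r_s\le-2C_0$, and that the last condition in \eqref{cc} holds. On $\U_\delta\setminus\U_{\delta/2}$ we have $r_s\ge\delta^\kappa/C\ge4C_1t^{1+\varepsilon}$. For $s=\delta$ this holds on all of $\U_\delta$.

We claim that, for suitable $\delta$ and $t_0$ and all $s$,
\begin{equation}\label{boot}
|m|+|\nabla m|\le p_s^6\quad\text{on }\U_\delta .
\end{equation}
At points where $p_s\ge t_0$ we have $t\le2p_s$. There Step 2 gives \eqref{boot} with an extra factor $1/2$, once $\delta$ is fixed small enough. In particular \eqref{boot} holds for $s=\delta$.

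Suppose \eqref{boot} holds for all parameters in $[s,\delta]$. By \eqref{Qplus}, $\Q_+\ge2C_0-C\delta\ge C_0$ for these parameters. Proposition \ref{discs} shows that $(Z,r_s)$ strictly carries $\mu$. Apply \eqref{ce} with $N=1/2$. Since $r_s^{-3/2}p_s^6\le1$,
\begin{equation}\label{final}
\|p_s^{-10}m\|^2_{L^2(\U_{\delta/2})}+\sum_n\|v_n\|^2_{L^2(\U_{\delta/2})}\le C_\delta,
\end{equation}
with $C_\delta$ independent of $s$ and $t_0$.

Let $p=p_s(x)\le t_0$ and let $B$ be the intersection of $\U$ with the disc of radius $p/4$ about $x$. Then $B\subset\U_{\delta/2}$ and $p_s\asymp p$ on $B$. Taylor's formula gives
\[
|m(x)|+|\nabla m(x)|\le C\bigl(p^{-2}\|m\|_{L^2(B)}+p^7\|m\|_{C^8}\bigr)\le C'_\delta p^7 .
\]
If $t_0\le1/(2C_\delta')$, then \eqref{boot} holds everywhere with an extra factor $1/2$. The claim follows by continuity in $s$.

On $\{t<t_0\}$ we have $r_s\to0$ as $s\to0$. By \eqref{final}, $\mu_x((\zeta-Z(x))^n)=0$ there for all $n\ge1$, and $\mu_x(1)=0$ by assumption.
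\end{proof}

\section{Complex changes of variables}

\subsection{Operators with analytic coefficients}
Let $\mathcal L$ be the holomorphic extension to an open set in $\C^2$ of an operator with analytic coefficients. In holomorphic characteristic coordinates $(z,w)$, the equation $\mathcal Lu=0$ reads $u_{zw}+b_1u_z+b_2u_w+b_0u=0$. We use the following classical facts \cite[Chapter I]{Ve} in a coordinate bidisc $\mathcal B$.

The Riemann function $R(z,w;z',w')$ is holomorphic in $\mathcal B\times\mathcal B$. It equals $1$ on the diagonal and does not vanish where $z=z'$ or $w=w'$. For any $(z_0,w_0)\in\mathcal B$, the holomorphic solutions in $\mathcal B$ are exactly the functions
\begin{multline}\label{vekua}
u=u(z_0,w_0)R(\cdot\,;z_0,w_0)+\int_{z_0}^zf(s)R(\cdot\,;s,w_0)\,ds\\
+\int_{w_0}^wf_1(s)R(\cdot\,;z_0,s)\,ds
\end{multline}
with $f,f_1$ holomorphic. The middle terms are exactly the solutions vanishing on $\{z=z_0\}$, and the last terms are those vanishing on $\{w=w_0\}$. The inhomogeneous equation is solvable in $\mathcal B$, holomorphically in parameters. Finally, $\mathcal L$ in $(z,w)$ and $\mathcal L^t$ in $(z',w')$ map
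\[
G_0=\frac1{4\pi}R\log\bigl((z-z')(w-w')\bigr)
\]
to holomorphic functions.

Call a piecewise $C^2$ map $F$ from a plane domain to $\C^2$ \emph{admissible} if $z\circ F$ and $\overline{w\circ F}$ are locally bi-Lipschitz and preserve orientation. Then $\det DF\ne0$, and pulling back the coefficients defines a properly elliptic operator $F^*\mathcal L$. If $u$ is a holomorphic solution, then $u\circ F$ is a solution for $F^*\mathcal L$. The two factors under the logarithm have opposite winding numbers, so $G_0(Fx,Fy)$ is single valued near the diagonal. It has the singularity of a fundamental solution.

Let $D$ be a real disc with $z(D)\times w(D)\subset\mathcal B$. Every solution in $D$ extends holomorphically to $z(D)\times w(D)$. Indeed, in Green's representation formula on a circle the winding numbers still cancel when $z$ and $w$ vary independently. The same holds for equations with a right side holomorphic in $\mathcal B$. Applying this in each variable shows that, if $G$ is a Green function of a domain containing $D$, then $G-G_0$ is holomorphic in $(z(D)\times w(D))^2$. We write $G(Fx,Fy)$ for the resulting pullback near the diagonal, with some branch of the logarithm. By Green's formula it is a two-sided fundamental solution of $F^*\mathcal L$. The size of $D$ depends only on the principal part and on the domain in which the coefficients are holomorphic.

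\subsection{Continuation across a curve}
Let a smooth curve $\gamma$ divide a small disc $B$ about $0\in\gamma$ into an open side $W$ and a closed side $\U$. Let $\wt F$ be admissible and $\wt h\ne0$, both of class $C^{25}(\overline B)$. Put
\[
\wt L=\wt h\,(\wt F^*\mathcal L)\,\wt h^{-1},\qquad \wt G(x,y)=\wt h(x)G(\wt Fx,\wt Fy)/\wt h(y).
\]

\begin{proposition}\label{local}
Let $L$ be properly elliptic, with coefficients in $C^{25}(\U)$. Suppose that $\mathcal J:L^2(W)\to H^1(\U)$ is bounded and that, for compactly supported $f$, the function $\mathcal Jf$ solves $L\mathcal Jf=0$ and has the same Cauchy data on $\gamma$ as $\wt Gf$. Then near $0$ in $\U$
\[
L=h\,(F^*\mathcal L)\,h^{-1}
\]
with $F$ admissible and $h\neq0$. On $\gamma$ we have $F=\wt F$, and $h$ has the Cauchy data of $\wt h$.
\end{proposition}

Here the Cauchy data of each function are taken with respect to its own operator.

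\begin{proof}
\emph{Step 1. Transfer of solutions.} We use a doubly orthogonal basis, as in the theory of separately analytic functions \cite{Za}. Choose annuli $A_1\Subset A\Subset B$ about $0$ and a disc $A_0\Subset A\cap W$. The restriction operator from $\{v\in L^2(A):\wt L^tv=0\}$ to $L^2(A_0)$ is injective and compact. Let $\lambda_n>0$ be its singular values and $\phi_n$ the corresponding orthonormal basis. This operator is a product of arbitrarily many Hilbert--Schmidt restriction operators, so $\sum\lambda_n^\theta<\infty$ for every $\theta>0$. By \eqref{three}, $\|\phi_n\|_{L^2(A_1)}\le C\lambda_n^\theta$ for some $\theta>0$.

Put $f_n=\lambda_n^{-2}1_{A_0}\overline{\phi_n}$. For $x$ near $0$,
\begin{equation}\label{coef}
\wt Gf_n(x)=(\wt G(x,\cdot),\phi_n)_{L^2(A)} .
\end{equation}
So the Cauchy data of $\mathcal Jf_n$ are bounded near $0$, together with their derivatives, while $\|\mathcal Jf_n\|_{H^1}\le C/\lambda_n$. Proposition \ref{near} and Schauder estimates give $\|\mathcal Jf_n\|_{C^{22}(\U_\delta)}\le C\lambda_n^{-\theta/2}$ for some $\delta$.

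Let $u$ be a holomorphic solution in a bidisc containing $\wt F(\overline B)$, and let $\wt u=\wt h\,u\circ\wt F$. Take $\chi\in C_0^\infty(B)$ equal to $1$ near $0$, with $\operatorname{supp}\nabla\chi\subset A_1$. Take a smooth $\psi$ equal to $1$ near $\U$. Then $\wt L(\psi\chi\wt u)=f'+f''$, where $f'=\psi\wt L(\chi\wt u)$ is supported in $A_1$ and $f''$ has compact support in $W$. Define
\[
Tu=\sum_n\Bigl(\int f'\phi_n\Bigr)\mathcal Jf_n+\mathcal Jf''.
\]
The series converges in $C^{22}(\U_\delta)$, and $LTu=0$. By \eqref{coef}, $Tu$ has the Cauchy data of $\wt G(f'+f'')=\wt u$ near $0$. Hence $Tu$ does not depend on $\psi$. For every neighborhood $O$ of $\U$ in $B$ we therefore have
\begin{equation}\label{T}
\|Tu\|_{C^{22}(\U_\delta)}\le C_O\sup_O|\wt u| .
\end{equation}

\emph{Step 2. The first complex structure.} Let $(z,w)(\wt F(0))=0$ and $\wt z=z\circ\wt F$. Rotate $z$, replace it by $z+iKz^2$ with $K$ large, and shrink $B$. Then $\im\wt z\ge0$ on $\U$. For a polynomial $f$ put
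\[
V_\zeta f=\int_\zeta^zf(s)R(\cdot\,;s,0)\,ds,\qquad
\mu_{x,\zeta}(f)=U\bigl[TV_\zeta(f-f(\zeta))\bigr](x),
\]
and let $H(x,\zeta)=U[TV_\zeta1](x)$. Then
\begin{equation}\label{dzeta}
\partial_\zeta\mu_{x,\zeta}(f)=-f'(\zeta)H(x,\zeta).
\end{equation}

Let $x\in\gamma$ and $\zeta=\wt z(x)$. The function $V_\zeta(f-f(\zeta))$ vanishes to second order at $\wt F(x)$, so $\mu_{x,\zeta}=0$. The function $V_\zeta1$ vanishes there, and its differential is a nonzero multiple of $dz$. Comparing Cauchy data, we see that $TV_\zeta1$ vanishes at $x$, and that its differential $\xi\ne0$ satisfies $*\xi=-i\xi$ for the metric of $L$. Thus $H_-=0$ and $H_+\neq0$ at these points.

By \eqref{dzeta} and the implicit function theorem, the equation $\mu^+_{x,\zeta}(\mathrm{id})=0$ defines a function $\zeta=Z(x)$ near $0$, with $Z=\wt z$ on $\gamma$. Put $\mu_x=\mu_{x,Z(x)}$ and $m=\mu^-(\mathrm{id})$. Using \eqref{dzeta} again,
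\[
\mathcal D[\mu(f)]=-f'(Z)\,(H_+X_+Z,\ H_-X_-Z).
\]
This proves \eqref{A1}. For $f=\mathrm{id}$ it reads
\[
a_0m=-H_+X_+Z,\qquad (X_-+a_-)m=-H_-X_-Z,
\]
which proves \eqref{A2}. In particular $X_+Z(0)=0$. After a dilation, $Z=x_1+ix_2+O(|x|^2)$ in the coordinates of Section 2. Since $\im Z\ge0$ on $\gamma$, the same holds in $\U$ near $0$. Now \eqref{T}, with integration along segments in $V_\zeta$, gives \eqref{A3}.

Proposition \ref{vanish} yields $\mu=0$ near $0$, and then $H_-(x,Z(x))=0$. Therefore $TV_{Z(x)}f(x)=0$ for all $f$. In other words, $Tu(x)=0$ whenever $u$ vanishes on $\{z=Z(x)\}$.

\emph{Step 3.} Exchange $z$ and $w$ and reverse the orientation. We obtain an orientation reversing function $Z'$, equal to $w\circ\wt F$ on $\gamma$, such that $Tu(x)=0$ whenever $u$ vanishes on $\{w=Z'(x)\}$. The map $F$ with coordinates $(Z,Z')$ is admissible. Apply \eqref{vekua} with $(z_0,w_0)=F(x)$. It gives
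\[
Tu(x)=h(x)u(F(x)),\qquad h(x)=\bigl(TR(\cdot\,;F(x))\bigr)(x).
\]
Comparing Cauchy data on $\gamma$, we find that $h$ has the Cauchy data of $\wt h$. Finally, $L(h\,u\circ F)=0$ for all holomorphic solutions $u$. Their $2$-jets at a point fill the hyperplane defined by $\mathcal L$. So $L$ is proportional to $h(F^*\mathcal L)h^{-1}$, and the normalization $d*d$ makes the two equal.
\end{proof}

\subsection{Charts}\label{charts}
Let $\Omega'\supset\Omega$ be a smooth domain such that $\omega=\Omega'\setminus\overline\Omega$ is nonempty and connected, and the closure of $\Gamma=\partial\Omega\cap\Omega'$ lies in $\wt\Gamma$. Let $L_1$ have smooth coefficients in $\overline{\Omega'}$, with zero not a Dirichlet eigenvalue in $\Omega'$ or in $\Omega$. Let $L_2$ be of the form \eqref{op}, with coefficients in $C^{30}(\overline\Omega)$ and $\mathcal C_{L_2}=\mathcal C_{L_1}$.

Extend $L_2$ to $\omega$ by the coefficients of $L_1$, understanding $d*d$ in the weak sense. By equality of the data, solutions of the two Dirichlet problems in $\Omega'$ with sources in $\omega$ correspond to each other and agree in $\omega$. By G\aa rding's inequality both problems have index zero. So both have Green operators $G_1,G_2$, whose kernels agree in $\omega\times\omega$.

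Fix a disc $E\Subset\omega$, and for $f\in C_0^\infty(E)$ write
\[
u_k=G_kf,\qquad v_k=G_k^tf,\qquad k=1,2.
\]
On $\partial\Omega$ we have $u_1=u_2$ and $v_1=v_2$. These traces are smooth and vanish outside $\Gamma$. We need two standard facts.
\begin{itemize}
\item[(a)] At a point of $\Omega\cup\Gamma$, the $1$-jets of the functions $u_k|_{\overline\Omega}$ fill $\C^3$. At a point of $\Omega$, some $v_k$ is nonzero.
\item[(b)] For $x\in\Omega$ and $y\in\Omega'\setminus\{x\}$, the functionals $f\mapsto u_k(x)$ and $f\mapsto u_k(y)$ are linearly independent.
\end{itemize}
Indeed, suppose that a distribution $\alpha$ of order at most one, with finite support in $\Omega$, annihilates all $u_k$. The locally integrable function $G_k^t\alpha$ vanishes in $E$. By unique continuation it vanishes almost everywhere, so $\alpha=0$. The same argument applies to $v_k$, and to $u_1$ at points of $\Gamma$. On $\Gamma$, the $1$-jets of $u_2$ correspond bijectively to those of $u_1$ through the Cauchy data. If $y\notin\Omega$, a relation in (b) continues to a relation between $G_k(x,\cdot)$ and $G_1(y,\cdot)$ in $\omega$. The first is nonzero and belongs to $H^1(\omega)$, and the second does not belong to $H^1(\omega)$.

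Now let $L_1$ be analytic. Let $\T\subset\C^2$ be an open set to which the coefficients of $L_1$, all $u_1$ and $v_1$, and $G_1$ near the diagonal extend as described above. A \emph{chart} at a point of $\Omega$ is a pair $(F,h)$ defined near that point, with $F$ admissible and $\T$-valued and $h\ne0$, such that
\begin{equation}\label{chart}
\begin{gathered}
L_2=h(F^*L_1)h^{-1},\qquad G_2(x,y)=h(x)G_1(Fx,Fy)/h(y),\\
u_2=h\,u_1\circ F,\qquad v_2=h^{-1}v_1\circ F\qquad\text{for all }f.
\end{gathered}
\end{equation}

\begin{proposition}\label{cont}
{\bf A)} Near each point of $\Gamma\cap\T$ there is a chart in $\Omega$ that extends to $\Gamma$ with $F=\mathrm{Id}$, $h=1$, $dh=0$.

{\bf B)} Let $W$ be a disc and $x_0\in\partial W\cap\Omega$. Let $\wt F,\wt h$ be of class $C^{25}$ near $x_0$, with $\wt F(x_0)\in\T$ and $\wt h\det D\wt F\neq0$. If $(\wt F,\wt h)$ is a chart at all points of $W$ near $x_0$, then its restriction to $W$ extends to a chart at $x_0$.
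\end{proposition}

\begin{proof}
In case A take $W=\omega$, $\wt F=\mathrm{Id}$ and $\wt h=1$. In case B, $d(z\circ\wt F)$ and $d(w\circ\wt F)$ are nonzero at $x_0$. By continuity they are annihilated there by the fields $X_+$ and $X_-$ of $L_2$, respectively, so $\wt F$ is admissible. In both cases $G_2=\wt G$ on $W\times W$ near the point in question; in case B this follows by unique continuation from the diagonal. Hence Proposition \ref{local} applies with $\mathcal Jf=G_2f|_\U$.

Glue the resulting pair to $(\wt F,\wt h)|_W$. The glued map is admissible, and neither $h$ nor the restriction of $*dh$ jumps across the curve. So the first identity in \eqref{chart} holds weakly in a full neighborhood. The two sides of each of the last two identities solve the same equation and agree in $W$, so they agree nearby. The two sides of the second identity are two-sided fundamental solutions that agree on $W\times W$. Unique continuation in $x$, and then in $y$, finishes the proof.
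\end{proof}

\section{Proof of Theorems \ref{non} and \ref{invis}}

\begin{proof}[Proof of Theorem \ref{non}]
Let $\xi\not\equiv0$ be a smooth real vector field supported in a small disc $D$ where the coefficients are analytic. Put $F_\varepsilon=\mathrm{Id}+i\varepsilon\xi$. Define $L_\varepsilon=F_\varepsilon^*L$ in $D$ and $L_\varepsilon=L$ elsewhere. Then $L_\varepsilon\to L$ in $\mathcal E$, so its Dirichlet problem is uniquely solvable for small $\varepsilon$.

Every solution $u$ of $Lu=0$ extends to $z(D)\times w(D)$. The function $u\circ F_\varepsilon$ solves the equation for $L_\varepsilon$ and equals $u$ outside $D$. Thus the Cauchy data agree. If $L$ is the operator of $\sigma$, then $L_\varepsilon$ is that of $F_\varepsilon^*\sigma$.

Suppose that \eqref{equiv} holds with $L_1=L$ and $L_2=L_\varepsilon$. Then $F$ is holomorphic for the complex structures defined by the fields $X_+$. So is the map equal to $z^{-1}\circ z\circ F_\varepsilon$ in $D$ and to the identity elsewhere, where $z^{-1}$ is the inverse of $z|_D$. The two maps agree on $\wt\Gamma$, hence everywhere. Thus $z\circ F=z\circ F_\varepsilon$ in $D$. Similarly $w\circ F=w\circ F_\varepsilon$. This gives $F=F_\varepsilon$, which is impossible for $\varepsilon\ne0$ because $F$ is real.
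\end{proof}

\begin{proof}[Proof of Theorem \ref{invis}]
We first fix notation for any complex conductivity. Put $g=\sigma^{-1}$ and $\varkappa=\sqrt{\det\sigma}$. Then
\begin{equation}\label{Ls}
\dv(\sigma\nabla u)=\Delta_gu+\langle d\log\varkappa,du\rangle_g,\qquad
\nu\cdot\sigma\nabla u=\varkappa\,\partial_{\nu_g}u.
\end{equation}
The principal symbol of $\Lambda_\sigma$ is $\varkappa|\xi|$. So $\Lambda_\sigma$ determines $\varkappa|_{\wt\Gamma}$, and hence the data $\mathcal C_L$ of the operator in \eqref{Ls}.

Let $\sigma=F^*I$ with $F|_{\partial\Omega}=\mathrm{Id}$. For a harmonic polynomial $u$, Piola's identity shows that $u\circ F$ solves the conductivity equation, with the same voltage and current as $u$. The traces of these polynomials are dense, so $\Lambda_\sigma=\Lambda_I$.

Conversely, let $\Lambda_\sigma=\Lambda_I$. Let $F=(F_1,F_2)$ solve $\dv(\sigma\nabla F_k)=0$, with $F_k=x_k$ on $\partial\Omega$. Take $L_1=\Delta$, so that $z=x_1+ix_2$ and $w=x_1-ix_2$. Choose a disc $D$ so large that $\T=z(D)\times w(D)$ contains $\overline\Omega\cup F(\overline\Omega)$. Choose a larger disc $\Omega'$, and take $E$ outside $\overline D$.

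Let $O\subset\Omega$ be the open set where $(F,1)$ is a chart. If $(\widehat F,h)$ is a chart, then $h$ and $h\widehat F_k$ are solutions. By Proposition \ref{cont}\,A and uniqueness in the Cauchy problem, $O$ contains a collar of $\partial\Omega$, and $\det DF\neq0$ on $\partial\Omega$.

If $O\ne\Omega$, some disc in $O$ has a boundary point $x_0\in\Omega\setminus O$. The functions $u_2$ and $u_1\circ F$ have the same $1$-jet at $x_0$, so $\det DF(x_0)\ne0$ by (a). Proposition \ref{cont}\,B and unique continuation give $x_0\in O$, a contradiction. Hence $O=\Omega$. The first identity in \eqref{chart} now gives $\sigma/\varkappa=F^*I$ and $d\varkappa=0$. Since $\varkappa=1$ on $\partial\Omega$, the proof is complete.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{cond}}

Sufficiency follows by a change of variables in both theorems, so we prove necessity.

Let $\mathcal E_0\subset\mathcal E$ be the open dense set of operators for which zero is not a Dirichlet eigenvalue. Let $L_1\in\mathcal E_0$. Extend its coefficients smoothly, and obtain $\Omega'$ as in Section \ref{charts} by pushing out a small arc of $\wt\Gamma$. The $2$-form
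\[
V(L)=\bigl(q-\tfrac12\dv_gY-\tfrac14g(Y,Y)\bigr)\,dV_g
\]
is unchanged by gauge transformations and commutes with pullbacks.

We construct special approximations of $L_1$. Put
\[
b_\lambda=\lambda^{-1/2}e^{-\sqrt\lambda}(\cos\lambda x_1+\cos\lambda x_2).
\]
As $\lambda\to\infty$, this entire function tends to zero in $C^\infty(\R^2)$. It also tends to zero in $C^{1/4}$ on the tube $\max_k|\im x_k|\le\lambda^{-1/2}$. On the boundary of that tube, $|\nabla b_\lambda|\ge\sqrt\lambda/4$.

Choose operators with polynomial $g,Y,q$ that converge to $L_1$ in $C^\infty(\overline{\Omega'})$. Add $b_{\lambda_j}$ to the potential of the $j$-th one, and call the result $L_1^j$. Let open sets $D_j\Subset\Omega'\setminus\overline E$ exhaust $\Omega'\setminus\overline E$, and put
\[
\T_j=\{x+i\xi:\ x\in D_j,\ \max_k|\xi_k|<\lambda_j^{-1/2}\}.
\]
If $\lambda_j$ grows fast enough, then $L_1^j\to L_1$ in $C^\infty(\overline{\Omega'})$ and the following hold for large $j$.
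\begin{itemize}
\item[(B1)] $\T_j$ can serve as the set $\T$ for $L_1^j$. This is because $b_\lambda$ is entire, so the domains of extension do not depend on $\lambda$.
\item[(B2)] On $\T_j$ the form $V(L_1^j)$ is bounded uniformly in $j$. Its gradient tends to infinity uniformly on the part of $\partial\T_j$ where $\max_k|\xi_k|=\lambda_j^{-1/2}$.
\item[(B3)] For each $f$, we have $u_1^j(\cdot+i\xi)\to u_1$ and $v_1^j(\cdot+i\xi)\to v_1$ in $C^2_{\rm loc}(\Omega'\setminus\overline E)$, uniformly for $\max_k|\xi_k|\le\lambda_j^{-1/2}$.
\end{itemize}
To check (B3), take a cutoff function $\chi\in C_0^\infty(\Omega'\setminus\overline E)$. The function $u_1^j\circ(\mathrm{Id}+i\chi\xi)$ solves the Dirichlet problem in $\Omega'$ with source $f$ for the pulled back operator. The coefficients of this operator converge in $C^{1/4}$ to those of $L_1$, so Schauder estimates apply. The same is true for the transposes.

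\begin{proposition}\label{limit}
Let $L_2\in\mathcal E_0$. Suppose that $L_2^j\to L_2$ in $C^{30}(\overline\Omega)$ and $\mathcal C_{L_2^j}=\mathcal C_{L_1^j}$. Then $L_2$ is equivalent to $L_1$.
\end{proposition}

\begin{proof}
By continuity of the Dirichlet problem, $\mathcal C_{L_2}=\mathcal C_{L_1}$. Also $u_2^j\to u_2$ and $v_2^j\to v_2$ in $C^{25}(\overline\Omega)$. As in \cite{LTU}, we identify points through the values of solutions.

\emph{Step 1. Charts of uniform size.} Let $x_0,y_0\in\Omega\cup\Gamma$ be such that the functionals $f\mapsto u_2(x_0)$ and $f\mapsto u_1(y_0)$ are proportional. By (a) we can choose three sources whose solutions $u_{k,0},u_{k,1},u_{k,2}$ have independent $1$-jets and satisfy $u_{k,0}\neq0$, at $y_0$ for $k=1$ and at $x_0$ for $k=2$. Put
\[
\Phi_k=(u_{k,1}/u_{k,0},\ u_{k,2}/u_{k,0}),
\]
and define $\Phi_k^j$ in the same way. Then $\Phi_2(x_0)=\Phi_1(y_0)$, and the differentials are invertible over $\C$.

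Let $B'$ be a small disc about $y_0$, and let $\T_j'$ be the convex part of $\T_j$ lying over $B'$. By (B3), $\Phi_1^j$ is bi-Lipschitz on $\T_j'$ and bounded in $C^2$, uniformly for large $j$. A chart for $(L_1^j,L_2^j)$ near $x_0$ with values in $\T_j'$ must therefore be
\begin{equation}\label{formula}
F_j=(\Phi_1^j)^{-1}\circ\Phi_2^j,\qquad h_j=u_{2,0}^j/(u_{1,0}^j\circ F_j).
\end{equation}
Choose a disc $B$ about $x_0$, with $B\cap\Omega$ connected, so small that for large $j$ the first relation forces $\re F_j\in\frac12B'$. Let $O_j\subset B\cap\Omega$ be the open set of points that have such a chart. We claim that, for large $j$, $O_j$ is either empty or all of $B\cap\Omega$.

On $O_j$, the matrices $DF_j$ and their inverses are uniformly bounded. Let $I_k^j$ be the quotient of $V(L_k^j)$ by the wedge product of the differentials of the components of $\Phi_k^j$. By \eqref{chart},
\[
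I_2^j=I_1^j\circ F_j .
\]
The gradient of the left side is uniformly bounded. Hence $\nabla I_1^j$, and with it $\nabla V(L_1^j)$, is uniformly bounded on $F_j(O_j)$. By (B2), for large $j$ the closure of $F_j(O_j)$ lies in $\T_j'$.

If the claim fails, some disc $W\subset O_j$ has a boundary point $x_*\in(B\cap\Omega)\setminus O_j$. The Lipschitz map $F_j|_W$ has a limit in $\T_j'$ at $x_*$. So \eqref{formula} defines a $C^{25}$ extension of $(F_j,h_j)$ near $x_*$. Proposition \ref{cont}\,B gives $x_*\in O_j$, a contradiction.

Suppose that $O_j$ is nonempty for all large $j$. The limit points of $F_j(x)$ are real, and $\Phi_1$ is an embedding near $y_0$. By \eqref{formula} and (B3), $(F_j,h_j)$ converges on $B\cap\Omega$, with two derivatives, to a smooth pair $(F,h)$. Here $F=\Phi_1^{-1}\circ\Phi_2$ is a \emph{real} local diffeomorphism, $h\ne0$, and
\begin{equation}\label{real}
L_2=h(F^*L_1)h^{-1},\qquad u_2=h\,u_1\circ F,\qquad v_2=h^{-1}v_1\circ F .
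\end{equation}

\emph{Step 2. The global map.} Let $\mathcal R$ consist of the pairs $(x,y)\in\Omega\times\Omega'$ such that, for all large $j$, there is a chart at $x$, and $F_j(x)\to y$. For a pair in $\overline{\mathcal R}\cap(\Omega'\times\Omega')$, the functionals $f\mapsto u_2(x)$ and $f\mapsto u_1(y)$ are proportional. Since $u_1=u_2$ outside $\Omega$, (b) shows that for such a pair $x\in\Omega$ if and only if $y\in\Omega$. It also shows that $\mathcal R$ is the graph of an injective map.

Apply Step 1 with $x_0=y_0\in\Gamma$. By Proposition \ref{cont}\,A the sets $O_j$ are nonempty, so $\mathcal R\neq\emptyset$. The limit pair satisfies $F=\mathrm{Id}$, $h=1$ and $\partial_\nu h=0$ on an arc $\Gamma_1\subset\Gamma$, because $u_1$ and $u_2$ have the same Cauchy data there. Next apply Step 1 at points of $\overline{\mathcal R}\cap(\Omega\times\Omega)$. It shows that $\mathcal R$ is closed in $\Omega\times\Omega$ and is locally the graph of a diffeomorphism satisfying \eqref{real}.

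On $\overline{\mathcal R}$ we have
\[
u_2(x)v_2(x)=u_1(y)v_1(y),
\]
where the sources of $u_k$ and of $v_k$ may be chosen independently. These products vanish on $\partial\Omega\setminus\Gamma$. By (a), they do not all vanish at any point of $\Omega$. So no point of $\overline{\mathcal R}$ has exactly one coordinate in $\Omega$. Both projections of $\mathcal R$ are therefore open and closed in $\Omega$. Thus $F$ is a diffeomorphism of $\Omega$, and \eqref{real} holds everywhere.

\emph{Step 3. The boundary.} The map $F$ is biholomorphic for the two complex structures defined by the fields $X_+$. These are smooth on $\overline\Omega$. By the Kellogg--Warschawski theorem, $F$ extends to a smooth diffeomorphism of $\overline\Omega$. The first-order terms in \eqref{real} show that $dh/h$ is smooth on $\overline\Omega$. Hence $h$ is smooth and nonvanishing there.

Let $\varphi\in C_0^\infty(\wt\Gamma)$, and let $\varphi_k$ solve $L_k\varphi_k=0$ with boundary value $\varphi$. Then $\varphi_2$ and $h\,\varphi_1\circ F$ have the same Cauchy data on $\Gamma_1$, so they coincide. Thus $\varphi=h\,\varphi\circ F$ on $\partial\Omega$ for every $\varphi$. This gives $F=\mathrm{Id}$ and $h=1$ on $\wt\Gamma$. Equality of the Neumann data then gives $\partial_\nu h=0$ on $\wt\Gamma$.
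\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the category argument of Fort \cite{Fo}. Consider the operators in $\mathcal E_0$ whose coefficients have $C^{31}$ norm at most $n$, which satisfy $\re g\ge I/n$, and whose inverse $H^{-1}\to H^1_0$ has norm at most $n$. Let $\mathcal K_n$ be their closure in $C^{30}$. It is a compact metric space, and the Dirichlet-to-Neumann map is continuous on it.

Choose a countable base of closed balls $\mathcal K_{n,l}$ in $\mathcal K_n$. The set
\[
\mathcal F_{n,l}=\{L_1\in\mathcal E_0:\ \mathcal C_{L_1}=\mathcal C_{L}\text{ for some }L\in\mathcal K_{n,l}\}
\]
is closed in $\mathcal E_0$, so its boundary is nowhere dense. Hence
\[
\mathcal E_*=\mathcal E_0\setminus\bigcup_{n,l}\partial\mathcal F_{n,l}
\]
is residual.

Let $L_1\in\mathcal E_*$ and $\mathcal C_{L_2}=\mathcal C_{L_1}$. By uniqueness in the Cauchy problem, $L_2\in\mathcal E_0$. So $L_2\in\mathcal K_n$ for some $n$. Whenever $L_2\in\mathcal K_{n,l}$, the operator $L_1$ lies in the interior of $\mathcal F_{n,l}$, and so $L_1^j\in\mathcal F_{n,l}$ for large $j$. We can therefore choose $L_2^j\to L_2$ in $\mathcal K_n$ with $\mathcal C_{L_2^j}=\mathcal C_{L_1^j}$. Proposition \ref{limit} completes the proof.
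\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
The operators \eqref{Ls} belong to $\mathcal E_0$. To repeat the preceding proof in the Baire space of complex conductivities, we only need approximations within this class that satisfy (B1)--(B3).

Take polynomial approximations of $\sigma_1$ and multiply them by $\exp(2\lambda^{-2}b_\lambda)$. Up to a scalar factor, this only adds $2\lambda^{-2}\nabla_gb_\lambda$ to $Y$. The function $V/dV_g$ changes by
\[
\lambda^{-1/2}e^{-\sqrt\lambda}\,(g^{11}\cos\lambda x_1+g^{22}\cos\lambda x_2)
\]
and by terms that tend to zero in $C^1$ on the tube. Since $g^{11}$ and $g^{22}$ do not vanish, (B1)--(B3) hold as before.

Thus, for generic $\sigma_1$, the equality $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$ implies that $\varkappa_1=\varkappa_2$ on $\wt\Gamma$ and that the two operators are equivalent. In \eqref{equiv}, both $h$ and $1$ are annihilated by $L_2$, and they have the same Cauchy data on $\wt\Gamma$. So $h=1$. The principal parts give $\sigma_2/\varkappa_2=F^*(\sigma_1/\varkappa_1)$. The first-order terms give $d\log\varkappa_2=d\log(\varkappa_1\circ F)$. Hence $\varkappa_2=\varkappa_1\circ F$ and $\sigma_2=F^*\sigma_1$.
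\end{proof}

\end{document}
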